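\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\epsilon}
\newcommand{\D}{\Delta}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\gain}{gain}

\title{Decomposing a Graph Into Spectral Expanders\\ Without the Cheeger Loss}
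\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By deleting $1\%$ of the edges of an $n$-vertex graph one can make every component have edge expansion $\Omega(1/\log n)$, and Moshkovitz and Shapira showed that this is essentially tight. Many applications need a spectral gap instead, and there the known bound is $\Omega(1/\log^2 n)$, by Cheeger's inequality. We show that the squaring is unnecessary.
\begin{itemize}
\item From any bounded-degree graph one can delete $1\%$ of the edges so that every component has spectral gap $1/\log^{1+o(1)}n$ and mixing time $\log^{1+o(1)}n$. Both bounds are optimal up to powers of $\log\log n$.
\item Alternatively, one can ensure that every component has at most $n^{\eta\log^{O(1)}(1/\eta)}$ eigenvalues above $1-\eta$. The decomposition of Arora, Barak and Steurer gives $n^{O(\eta^{1/3})}$, while the lower bound of Moshkovitz and Shapira has an exponent linear in $\eta$.
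\item The same bounds hold for graphs of arbitrary degrees, with edge-disjoint pieces whose vertex-disjoint cores contain $99\%$ of the edges.
\end{itemize}
The proof finds a weighted expander by trading energy against entropy, and then replaces the weights by a thin network of paths attached to a dense set of vertices.
\end{abstract}

\section{Introduction}\label{sec:intro}

Expander decomposition reduces a problem about an arbitrary graph to the same problem about expanders. In its basic form~\cite{GR,KVV,Trevisan}, it says that one can delete an $\e$-fraction of the edges of any $n$-vertex graph so that each remaining component has conductance $\Omega(\e/\log n)$. Moshkovitz and Shapira~\cite{MS} asked how good decompositions of this kind can be. They showed that $1/\log n$ is essentially the limit, even for bounded-degree graphs.

Often what one needs from the components is spectral information. This is the case in spectral sparsification~\cite{ST}, in algorithms for unique games~\cite{Trevisan,ABS}, and whenever a random walk is run inside a component. The standard way to obtain it is Cheeger's inequality, which gives a spectral gap of $\Omega(\e^2/\log^2 n)$; see~\cite[Section~7]{ST}. The examples of~\cite{MS} only rule out gaps much larger than $1/\log n$. As far as we know, the right power of $\log n$ was not known even for cubic graphs. Better decompositions are available for other notions of expansion, such as effective resistance diameter~\cite{AALO} and multicommodity flow~\cite{BJS}, but these do not improve the spectral gap.

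Our main result is that the right power is $1$. We write $\log$ for $\log_2$. For a graph $H$ and a function $g:V(H)\to\R$ let
$$Q_H(g)=\sum_{xy\in E(H)}(g(x)-g(y))^2\;,\qquad \|g\|^2=\sum_x g(x)^2\;.$$
Let $0=\lambda_1(H)\le\lambda_2(H)\le\cdots$ be the eigenvalues of $Q_H$, that is, of the Laplacian of $H$. Throughout, $0<\e\le1$, and $C$ in the statement of a result is an absolute constant.

\begin{theo}\label{theo:gap}
Let $G$ be a graph with $n\ge4$ vertices and maximum degree at most $\D$. One can delete at most an $\e$-fraction of the edges of $G$ so that every component $H$ with more than one vertex satisfies
$$\lambda_2(H)\ge\Big(\frac{\e}{C\D\log\log n}\Big)^{84}\cdot\frac1{\log n}\;.$$
\end{theo}

For fixed $\e$ and $\D\le(\log n)^{o(1)}$ this is $1/\log^{1+o(1)}n$. We have not tried to optimize the number $84$.

Theorem~\ref{theo:gap} is tight up to the power of $\log\log n$. By~\cite[Theorem~1 and Section~2.2]{MS}, for all large $n$ there is an $n$-vertex graph of average degree at least $8$ and maximum degree at most $48$ with the following property. If a subgraph $H$ contains a graph of average degree at least $4$, then $H$ has edge expansion $O((\log\log n)^2/\log n)$. Since $\lambda_2$ is at most twice the edge expansion, deleting half of the edges always leaves a component with $\lambda_2=O((\log\log n)^2/\log n)$.

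\subsection{Arbitrary degrees}

The dependence on $\D$ disappears if a piece may use a few edges that lie outside its own part of the vertex set.

\begin{definition}
An \emph{$\e$-near-decomposition} of $G$ is a family of edge-disjoint subgraphs $H_1,H_2,\ldots$ without isolated vertices, together with pairwise disjoint \emph{cores} $U_i\sub V(H_i)$, such that all but an $\e$-fraction of the edges of $G$ lie in the graphs $H_i[U_i]$.
\end{definition}

Let $\tilde\lambda_1(H)\le\tilde\lambda_2(H)\le\cdots$ be the eigenvalues of the normalized Laplacian, that is, of $Q_H(g)$ relative to $\sum_x\deg_H(x)g(x)^2$.

\begin{theo}\label{theo:general}
Every graph on $n\ge4$ vertices has an $\e$-near-decomposition in which every piece satisfies
$$\tilde\lambda_2(H_i)\ge\Big(\frac{\e}{C\log\log n}\Big)^{84}\cdot\frac1{\log n}\;.$$
\end{theo}

The graphs of~\cite{MS} show that this too is tight up to the power of $\log\log n$, since for $\e\le1/2$ one of the graphs $H_i[U_i]$ has average degree at least $4$.

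\subsection{Small sets}

Both theorems follow from a stronger statement, in which functions of smaller support have proportionally more energy. In the language of~\cite{GMT}, it bounds the spectral profile of each component.

\begin{theo}\label{theo:main}
Let $1\le k\le\log n$, and let $G$ have at most $n$ vertices and maximum degree at most $\D$. Put $\gamma=(\e/(C\D\log 2k))^{84}$. One can delete at most an $\e$-fraction of the edges of $G$ so that the following holds for every component $H$. If $H$ has $m$ vertices and $g:V(H)\to\R$ has support of size $1\le s\le m/n^{1/k}$, then
\begin{equation}\label{eq:good}
Q_H(g)\ge\gamma\cdot\frac{\ln(m/s)}{\ln n}\cdot\|g\|^2\;.
\end{equation}
\end{theo}

For $k=\log n$ this covers all $s\le m/2$. It then implies Theorem~\ref{theo:gap}, because the positive or the negative part of a second eigenvector has support of size at most $m/2$ and Rayleigh quotient at most $\lambda_2$. For constant $k$ there is no $\log\log n$ loss.

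\subsection{Paper overview}

Section~\ref{sec:app} contains the applications to mixing time and threshold rank. Theorem~\ref{theo:main} is proved in Section~\ref{sec:proof} and Theorem~\ref{theo:general} in Section~\ref{sec:general}. Two auxiliary lemmas are proved in Section~\ref{sec:add}, and Section~\ref{sec:conc} lists some open problems.

A function with Rayleigh quotient $\lambda$ yields a cut that costs about $\sqrt\lambda$, and a vertex may be involved in $\log n$ successive cuts. This is the source of $1/\log^2n$. If we split the graph smoothly into overlapping weighted pieces, then each step costs only $\lambda$. The same saving underlies Raz's counterexample to strong parallel repetition~\cite{Raz}, spherical cubes~\cite{KORW,AK}, and Cheeger inequalities with buffers~\cite{MMSV}. Smooth splitting, with entropy as the measure of progress as in localization schemes~\cite{CE}, leads to a \emph{weighted} graph with gap about $1/\log n$.

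The difficulty is to get rid of the weights, since a level set of the weights need not inherit the gap. We proceed in three steps.
\begin{enumerate}
\item We arrange that the ratio between the largest and the smallest weight is only $\exp((\log\log n)^{O(1)})$.
\item We group the vertices into clusters of large weight and small diameter, and connect the clusters by a sparse network of paths, as in the construction of ultrasparsifiers~\cite{KMST}. This \emph{skeleton} is unweighted and has a good gap, but its boundary may be as large as its size.
\item We attach \emph{ballast}, a larger set with small boundary that is spread evenly over the skeleton. The union has a small boundary and still has a good gap.
\end{enumerate}

\section{Applications of Main Results}\label{sec:app}

\subsection{Decomposing a graph into rapidly mixing pieces}

A spectral gap of order $1/\log^2n$ gives mixing time $O(\log^3n)$. On the other hand, mixing time is at least a constant times the inverse gap, so by~\cite{MS} one cannot guarantee less than $\log^{1-o(1)}n$. Theorem~\ref{theo:main} attains this exponent. For vertex weights $w\ge0$ let
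$$\Ent_w(g)=\inf_{c>0}\sum_x w(x)\big(g(x)^2\ln(g(x)^2/c)-g(x)^2+c\big)\;.$$
This is the usual entropy of $g^2$. Each summand is non-negative, so $\Ent_w$ is monotone in $w$. By \emph{mixing time} we mean the $L^2$ mixing time of the continuous-time simple random walk.

\begin{coro}\label{coro:mix}
In Theorem~\ref{theo:gap} one can also ensure that every component $H$ satisfies the logarithmic Sobolev inequality
\begin{equation}\label{eq:lsi}
\Ent_{\one}(g)\le(C\D\log\log n/\e)^{84}\cdot\log n\cdot Q_H(g)\qquad\text{for all }g\;,
\end{equation}
and has mixing time at most $(C\D\log\log n/\e)^{85}\log n$.
\end{coro}

\begin{proof}
We use two known facts about a finite irreducible reversible chain with stationary measure $\pi$ and inverse log-Sobolev constant $t_{LS}$. Hermon and Peres~\cite[Theorem~1.2]{HP} showed that $t_{LS}\le17\max_{\pi(A)\le1/2}\ln(1/\pi(A))/\lambda(A)$, where $\lambda(A)$ is the least Rayleigh quotient of a function supported on $A$. Diaconis and Saloff-Coste~\cite{DS} showed that the $L^2$ mixing time is $O(t_{LS}\cdot\ln\ln(16/\min\pi))$.

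Take $k=\log n$ in Theorem~\ref{theo:main}. The first fact, applied to the walk that crosses each edge of $H$ at rate $1/\D$, gives $\Ent_\one(g)\le17\gamma^{-1}\ln n\cdot Q_H(g)$. This is~(\ref{eq:lsi}). Since $\Ent_{\deg}\le\D\Ent_\one$, the simple random walk has $t_{LS}\le17\D\gamma^{-1}\ln n$. Now apply the second fact.
\end{proof}

\subsection{Decomposing a graph into pieces of low threshold rank}

For a subgraph $H$ of a graph of maximum degree $\D$, let $H^*$ be $H$ made $\D$-regular by adding loops. Let $\rank_{1-\eta}(H^*)$ be the number of its adjacency eigenvalues of absolute value greater than $(1-\eta)\D$. The subexponential algorithm of Arora, Barak and Steurer~\cite{ABS} for unique games rests on the fact that, after deleting an $\e$-fraction of the edges, every component has
$$\rank_{1-\eta}(H^*)\le n^{O((\eta/\e^2)^{1/3})}$$
(see~\cite[Theorem~5.6]{Steurer}). Moshkovitz and Shapira~\cite{MS} proved a lower bound of $n^{\eta/(\log\log n)^3}$, using graphs of maximum degree $O(\log\log\log n)$. We show that for such degrees the lower bound has the right power of $\eta$.

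\begin{coro}\label{coro:rank}
Let $1/\log n\le\eta\le1/2$. From any $n$-vertex graph of maximum degree $\D$ one can delete at most an $\e$-fraction of the edges so that every component $H$ satisfies
$$\rank_{1-\eta}(H^*)\le n^{\eta\,(C\D\log(1/\eta)/\e)^{85}}\;.$$
\end{coro}

We need the following heat kernel estimate. It is a standard consequence of a spectral profile bound~\cite{GMT}, and we prove it in Section~\ref{sec:add}.

\begin{lemma}\label{lemma:heat}
Let $H$ be a component as in Theorem~\ref{theo:main}, with Laplacian $L$, and let $t=\gamma^{-1}\ln k\ln n$. Then $\tr e^{-2tL}\le4n^{1/k}$. Hence, for any $x\ge0$, at most $4n^{1/k+2x\gamma^{-1}\ln k}$ eigenvalues of $L$ are at most $x$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{coro:rank}]
Apply Theorem~\ref{theo:main} with $k=1/\eta$. The adjacency matrix of $H^*$ is $A=\D I-L$. Lemma~\ref{lemma:heat} with $x=\eta\D$ bounds the number of eigenvalues of $A$ above $(1-\eta)\D$. Since $A$ has non-negative entries, $\tr e^{-2t(\D I+A)}\le\tr e^{-2t(\D I-A)}$, so the same bound holds for the eigenvalues below $-(1-\eta)\D$. In total there are at most $8n^{\eta+2\eta\D\gamma^{-1}\ln(1/\eta)}$ of them, and $8\le n^{3\eta}$.
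\end{proof}

Both applications extend to all graphs, as we show in Section~\ref{sec:general}.

\begin{coro}\label{coro:general}
Let $G$ be any graph on $n\ge4$ vertices.
\begin{enumerate}
\item The pieces in Theorem~\ref{theo:general} can be taken to have mixing time at most $(C\log\log n/\e)^{85}\log n$.
\item For $1/\log n\le\eta\le1/2$, there is an $\e$-near-decomposition of $G$ in which the random walk matrix of every piece has at most $n^{\eta(C\log(1/\eta)/\e)^{85}}$ eigenvalues above $1-\eta$.
\end{enumerate}
\end{coro}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

Fix $n,k,\D,\e$ and a sufficiently large absolute constant $C_0$, and put
$$P=\frac{C_0\D\log2k}{\e}\;,\qquad\gamma=P^{-84}\;,\qquad\nu=\frac{\ln n}{k}\ge\ln2\;.$$
We use freely that $P$ is large and that $\D$ and $\log 2k$ are at most $P/C_0$. All graphs in this section have maximum degree at most $\D$.

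Call an $m$-vertex graph $H$ \emph{good} if~(\ref{eq:good}) holds for every $g$ with support of size $1\le s\le e^{-\nu}m$. A graph with fewer than $e^\nu$ vertices is good, and so is each component of a good graph. We write $\partial Y$ for the set of edges with exactly one end in $Y$, and $e(Y,Y')$ for the number of edges between disjoint sets $Y,Y'$. A set $Y$ is \emph{$\beta$-closed} if it is non-empty and $|\partial Y|\le\beta|Y|$.

We need two standard facts. The first is the level-set form of Cheeger's inequality.

\begin{fact}\label{fact:cheeger}
The support of any $g\ne0$ on a graph $H$ contains a $\beta$-closed set, where $\beta=\sqrt{2\D\, Q_H(g)}/\|g\|$.
\end{fact}

\begin{fact}\label{fact:tree}
A tree whose vertices have weights in $[0,M]$, of total weight at least $M>0$, can be partitioned into subtrees of weight between $M$ and $(\D+2)M$.
\end{fact}

For Fact~\ref{fact:tree}, root the tree. As long as its weight exceeds $(\D+2)M$, cut off the subtree of a lowest vertex whose subtree has weight at least $M$. That subtree has weight at most $(\D+1)M$.

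\subsection{Reduction to finding one piece}

We will deduce the theorem from the following lemma.

\begin{lemma}\label{lemma:core}
Let $G=(V,E)$ be a graph with $K:=\ln|V|\in[\nu,k\nu]$ in which every $P^{-1}$-closed set has at least $e^{K/2}$ vertices. Then some $P^{-1}$-closed set induces a good graph.
\end{lemma}

The next claim is a form of the trimming argument used in expander decomposition (compare~\cite{SW}).

\begin{claim}\label{claim:trim}
Let $Z$ be a $\beta$-closed set with no $\beta$-closed proper subset. Then every $Y\sub Z$ satisfies $|\partial Y|\le2e(Y,Z\sm Y)+\beta|Y|$.
\end{claim}

\begin{proof}
We may assume $Y\neq\emptyset$. Then
$\beta|Z\sm Y|\le|\partial(Z\sm Y)|=|\partial Z|-|\partial Y|+2e(Y,Z\sm Y)$, and $|\partial Z|\le\beta|Z|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}, assuming Lemma~\ref{lemma:core}]
It is enough to show that every graph $G'$ on at most $n$ vertices has an $(\e/2)$-closed set that induces a good graph. Indeed, we can then discard the isolated vertices of $G$, and repeatedly remove such a set after deleting its boundary. At most $2|E(G)|$ vertices are removed, so at most $\e|E(G)|$ edges are deleted.

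For $0\le i\le\lfloor\log k\rfloor+1$ let $Z_i$ be a smallest $(2i/P)$-closed set in $G'$. Note that $2i/P\le\e/2$. If some $Z_i$ has fewer than $e^\nu$ vertices we are done. Otherwise all the numbers $\ln|Z_i|$ lie in $[\nu,k\nu]$, so $|Z_{i+1}|\ge|Z_i|^{1/2}$ for some $i\le\lfloor\log k\rfloor$. By Claim~\ref{claim:trim}, a set that is $P^{-1}$-closed in $G'[Z_i]$ is $(2(i+1)/P)$-closed in $G'$. In particular it has at least $|Z_i|^{1/2}$ vertices. So Lemma~\ref{lemma:core} applies to $G'[Z_i]$ and gives the required set.
\end{proof}

The rest of the section proves Lemma~\ref{lemma:core}. Let $G$ be as in the lemma, write $Q=Q_G$, and suppose for contradiction that \emph{no $P^{-1}$-closed set induces a good graph}. The usual argument for finding a sublinear expander (see~\cite{SS}) then lets us shrink closed sets cheaply.

\begin{claim}\label{claim:shrink}
Let $\varphi=P^{-6}$ and $t\ge1$, and let $Y$ be $\beta$-closed, where $\beta+\varphi t\le P^{-1}$. Then $Y$ contains a $(\beta+\varphi t)$-closed set with fewer than $2^{1-t}|Y|$ vertices.
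\end{claim}

\begin{proof}
Put $s_0=2^{-t}|Y|$ and $\psi(A)=|\partial A|/|A|+\varphi\max\{0,\log(|A|/s_0)\}$. Then $\psi(Y)\le\beta+\varphi t$. Let $A$ be a smallest non-empty subset of $Y$ with $\psi(A)\le\beta+\varphi t$. It is $(\beta+\varphi t)$-closed, so we only have to rule out $|A|\ge2s_0$.

Suppose $|A|\ge2s_0$, and let $A=A_1\cup A_2$ be a partition with $0<|A_1|\le|A|/2$. Then
$$|A_1|\psi(A_1)+|A_2|\psi(A_2)\le|A|\psi(A)+2e(A_1,A_2)-\varphi|A_1|\;,$$
so the minimality of $A$ gives $e(A_1,A_2)>\varphi|A_1|/2$. By Fact~\ref{fact:cheeger}, every $g$ supported on at most half of $A$ has $Q_{G[A]}(g)\ge\varphi^2\|g\|^2/(8\D)$. Thus $G[A]$ is good, a contradiction.
\end{proof}

Taking $Y=V$, $\beta=0$ and $t=P^5$, we get
\begin{equation}\label{eq:K}
K\ge P^4\;.
\end{equation}

\subsection{A weighted expander}

A \emph{weighting} is a non-zero function $f:V\to[0,\infty)$. It gives the vertex $x$ weight $f(x)^2$ and the edge $xy$ weight $f(x)f(y)$. Accordingly, let
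$$Q_f(g)=\sum_{xy\in E}f(x)f(y)(g(x)-g(y))^2\;.$$
Set
$$\alpha=\frac{1}{P^8K}\;,\qquad D=\frac{\nu}{P^3}\;,\qquad d=400D\;,$$
and note that $d\le K/4$. In this subsection we prove the following.

\begin{lemma}\label{lemma:weighted}
There is a weighting $f:V\to[0,1]$, of total weight $W=\|f\|^2\ge e^{K/3}$, such that:
\begin{enumerate}
\item[(i)] $f(x)^2\ge e^{-4P^2}$ for all $x\in\supp f$.
\item[(ii)] $Q(f)\le P^{-7}W$.
\item[(iii)] If $g$ has support of size $1\le s\le e^{-d}W$, then $Q_f(g)\ge\frac\alpha2\ln(W/s)\|fg\|^2$.
\item[(iv)] If $d\le1/2$, then for every $g$ there is $b\in\R$ with $Q_f(g)\ge\frac\alpha4\|f(g-b)\|^2$.
\end{enumerate}
\end{lemma}

We will repeatedly use the IMS localization formula (see~\cite{Simon}), which is easily checked edge by edge. If $\sum_iu_i^2=1$ on $\supp f$, then
\begin{equation}\label{eq:ims}
\sum_iQ(fu_i)=Q(f)+\sum_iQ_f(u_i)\;.
\end{equation}
In particular $Q(\sqrt{f_1^2+f_2^2})\le Q(f_1)+Q(f_2)$ for $f_1,f_2\ge0$.

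For a weighting $f$ let $\pi_f$ be the probability measure $f^2/\|f\|^2$, and let $h(f)$ be its Shannon entropy, with natural logarithms. Define also
$$\En(f)=\frac{Q(f)}{\|f\|^2}\;,\qquad\rho(f)=\frac{\|f\|_\infty^2\,|\supp f|}{\|f\|^2}\;.$$
A \emph{splitting} of $f$ is a finite family of weightings $f_i$ with $\sum_if_i^2=f^2$; zero functions in such a family are ignored. Its \emph{random piece} $f'$ equals $f_i$ with probability $\|f_i\|^2/\|f\|^2$. We put
$$\cost=\E\,\En(f')-\En(f)\;,\qquad\gain=h(f)-\E\,h(f')\;.$$
The cost is non-negative by~(\ref{eq:ims}). The gain is the expected relative entropy of $\pi_{f'}$ with respect to $\pi_f$, so it is non-negative too. Costs and gains add up in expectation when the pieces are split further. For $a>0$ let
$$\Gamma_a(f)=\max\big(\gain-\cost/a\big)\in[0,h(f)]\;,$$
where the maximum is over all splittings of $f$. It is attained by Carath\'eodory's theorem, since splittings correspond to ways of writing $\pi_f$ as a convex combination, and $\En$ and $h$ are continuous functions of $\pi_f$. All these quantities are invariant under scaling $f$.

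We want a weighting with $\Gamma_\alpha$ small. The pieces of an optimal splitting have $\Gamma_\alpha=0$, but we have no control over their $\rho$. The following claim gains such control at the price of only halving $\Gamma$.

\begin{claim}\label{claim:step}
Let $J\le P$ be a positive integer, and let $\alpha\le a'<a\le2\alpha$ with $a-a'=\alpha/J$. Every weighting $f$ has a splitting whose random piece satisfies
$$\E\,\Gamma_{a'}(f')\le\tfrac12\Gamma_a(f)\;,\qquad\E\,\En(f')\le\En(f)+8J\alpha\,\Gamma_a(f)\;,\qquad\E\,\rho(f')\le2e^{4P}\rho(f)\;.$$
\end{claim}

\begin{proof}
Let $(fu_i)$, with $u_i\ge0$, be a splitting that attains $\Gamma_{a'}(f)$, and let $c$ be its cost. Its gain is at least $c/a'$. Hence $\Gamma_a(f)\ge c/a'-c/a\ge c/(2Ja')$, that is,
\begin{equation}\label{eq:c}
c/a'\le2J\,\Gamma_a(f)\;.
\end{equation}

We now cut each piece into smooth windows. For an integer $j$ let $\chi_j(z)=\cos(\pi(z-jP)/(2P))$ if $|z-jP|<P$, and $\chi_j(z)=0$ otherwise. The curve $z\mapsto(\chi_j(z))_j$ lies on the unit sphere and has speed $\pi/(2P)$. Our splitting consists of the functions
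$$f_{ij}=f\,u_i\,\chi_j(\ln u_i)\;,$$
which we take to be $0$ where $fu_i=0$. For $p,q>0$ we have $pq\ln^2(p/q)\le(p-q)^2$, and therefore
$$\sum_jQ_{fu_i}\big(\chi_j(\ln u_i)\big)\le\frac3{P^2}\,Q_f(u_i)\;.$$
By~(\ref{eq:ims}), the windows add at most $3c/P^2$ to the cost. They do not decrease the gain. The total cost is thus at most $2c$, and the second assertion follows from~(\ref{eq:c}).

If we go on to split every $f_{ij}$ optimally for $a'$, we obtain a splitting of $f$. It cannot be better than the optimal splitting $(fu_i)$. Hence
$$\E\,\Gamma_{a'}(f')\le\frac{3c}{P^2a'}\le\frac{6J}{P^2}\,\Gamma_a(f)\le\frac12\Gamma_a(f)\;.$$

Finally, on the support of $f_{ij}$ we have $e^{(j-1)P}<u_i<e^{(j+1)P}$. So $\|f_{ij}\|_\infty^2\le e^{4P}u_i(x)^2\|f\|_\infty^2$ for every $x$ in this support. For given $x$ and $i$ there are at most two such $j$. Therefore
$$\E\,\rho(f')=\frac1{\|f\|^2}\sum_{i,j}\|f_{ij}\|_\infty^2|\supp f_{ij}|\le\frac{\|f\|_\infty^2}{\|f\|^2}\sum_{x\in\supp f}\sum_i2e^{4P}u_i(x)^2=2e^{4P}\rho(f)\;.\qedhere$$
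\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:weighted}]
Let $J=\lceil\log(4kP^3)\rceil$, so $J\le P/1000$. Start from the constant weighting, which has $\En=0$, $\rho=1$ and $\Gamma_{2\alpha}\le K$. Apply Claim~\ref{claim:step} $J$ times, each time passing to the random piece, while $a$ decreases from $2\alpha$ to $\alpha$. The resulting random weighting has
$$\E\,\Gamma_\alpha\le2^{-J}K\le D/4\;,\qquad\E\,\En\le16J\alpha K\;,\qquad\E\,\rho\le(2e^{4P})^J\;.$$
By Markov's inequality, some outcome $F$ exceeds none of these three bounds by more than a factor of $4$. Scaling so that $\|F\|_\infty=1$, we have
$$\Gamma_\alpha(F)\le D\;,\qquad\En(F)\le\tfrac12P^{-7}\;,\qquad|\supp F|\le e^{P^2}\|F\|^2\;.$$
By Fact~\ref{fact:cheeger}, the support of $F$ contains a $P^{-1}$-closed set. Hence $\|F\|^2\ge e^{K/2-P^2}$.

It remains to remove the parts of $F$ that violate (i), (iii) or (iv). Let $\SSS$ be the family of non-empty sets $S\sub\supp F$ with $\pi_F(S)\le e^{-d}$. By~(\ref{eq:K}) it contains all singletons of $\supp F$. Put $\tau=\alpha De^{-P^2}$. Consider all families of non-negative functions $f$ and $(f_S)_{S\in\SSS}$ with $\supp f_S\sub S$ and $f^2+\sum_Sf_S^2=F^2$, and choose one that minimizes
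$$\Psi=Q(f)+\tau|\supp f|+\sum_{S\in\SSS}\Big(Q(f_S)-\frac\alpha2\ln\frac1{\pi_F(S)}\cdot\|f_S\|^2\Big)\;.$$
A minimizer exists because the domain is compact and $\Psi$ is lower semicontinuous.

View the minimizer as a splitting of $F$, and let $A=\|F\|^{-2}\sum_S\|f_S\|^2\ln(1/\pi_F(S))$. Comparing with the choice $f=F$ shows that its cost is at most $\alpha A/2+\alpha D$. Its gain is at least $A$, since a measure supported on $S$ has relative entropy at least $\ln(1/\pi_F(S))$ with respect to $\pi_F$. Now $\Gamma_\alpha(F)\le D$ gives $A\le4D$. It follows that
\begin{equation}\label{eq:removed}
\sum_S\|f_S\|^2\le\frac Ad\|F\|^2\le\frac{\|F\|^2}{100}\;.
\end{equation}
So $W\ge0.99\|F\|^2\ge e^{K/3}$. It also follows that the cost is at most $3\alpha D\le3P^{-11}$, which gives (ii).

For (i), let $x\in\supp f$ and move the weight $f(x)^2$ from $f$ to $f_{\{x\}}$. By~(\ref{eq:ims}) this increases $\Psi$ by at most $2\D f(x)-\tau$. Therefore $f(x)\ge\tau/(2\D)$. Since $\tau\ge e^{-P^2}/(kP^{11})$ and $k\le2^P$, we get $f(x)\ge e^{-2P^2}$.

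Next, let $g$ be such that $S=\supp(fg)$ belongs to $\SSS$. For small $t>0$ replace $f$ by $f\sqrt{1-t^2g^2}$ and $f_S$ by $\sqrt{f_S^2+t^2f^2g^2}$. The support of $f$ does not change, and by~(\ref{eq:ims}) the increase in $\Psi$ is at most
$$t^2Q_f(|g|)-t^2\,\frac\alpha2\ln\frac1{\pi_F(S)}\cdot\|fg\|^2+O(t^4)\;.$$
This must be non-negative, so
\begin{equation}\label{eq:profile}
Q_f(g)\ge\frac\alpha2\ln\frac1{\pi_F(S)}\cdot\|fg\|^2\;.
\end{equation}
Item (iii) follows because $\pi_F(S)\le|S|/W$.

For (iv), let $b$ be a median of $g$ with respect to $\pi_f$, and let $g_+,g_-$ be the positive and negative parts of $g-b$. By~(\ref{eq:removed}), the supports of $fg_+$ and $fg_-$ have $\pi_F$-measure at most $0.51\le e^{-1/2}\le e^{-d}$. Apply~(\ref{eq:profile}) to $g_+$ and to $g_-$, and use $Q_f(g_+)+Q_f(g_-)\le Q_f(g)$.
\end{proof}

\subsection{The skeleton}

Fix $f$ and $W$ as in Lemma~\ref{lemma:weighted}, and put
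$$M=P^{34}\;,\qquad r=P^{21}\;,\qquad\mu(x)=f(x)^2+\sum_{y:\,xy\in E}f(x)f(y)\;.$$
Then $\mu(x)\le\D+1$ and $\mu(V)\le(\D+1)W$. If $xy$ is an edge with $f(x)\le f(y)$, then
$$f(x)f(y)\big(g(x)^2+g(y)^2\big)\le2f(x)f(y)(g(x)-g(y))^2+3f(y)^2g(y)^2\;.$$
Summing over the edges gives, for every $g$,
\begin{equation}\label{eq:mu}
\sum_x\mu(x)g(x)^2\le2Q_f(g)+(3\D+1)\|fg\|^2\;.
\end{equation}

\begin{claim}\label{claim:clusters}
The support of $f$ can be partitioned into \emph{clusters} $C$, each spanned by a tree $T_C\sub G$ of diameter at most $4r$, such that $M\le\mu(C)\le PM$ and $|C|\le e^{5P^2}$.
\end{claim}

\begin{proof}
All distances in this proof are in $G[\supp f]$. We first show that every ball of radius $r$ has $\mu$-measure at least $M$. Let $Y$ be a ball with $\|f\one_Y\|^2<M$, and let $Y'$ be the set of vertices at distance $1$ from $Y$. By Lemma~\ref{lemma:weighted}(i) and~(\ref{eq:K}) we have $|Y|\le e^{5P^2}\le e^{-K/4}W$. So Lemma~\ref{lemma:weighted}(iii) and Cauchy--Schwarz give
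$$\frac{\alpha K}8\|f\one_Y\|^2\le Q_f(\one_Y)\le\D\,\|f\one_Y\|\,\|f\one_{Y'}\|\;.$$
Thus $\|f\one_{Y'}\|^2\ge P^{-18}\|f\one_Y\|^2$. The weight of a ball starts at $e^{-4P^2}$ or more, and grows by a factor of at least $1+P^{-18}$ at each step until it reaches $M$. This takes at most $r$ steps.

Take a maximal set of centers at pairwise distance greater than $2r$, and grow a breadth-first forest from them. Each of its trees has depth at most $2r$ and contains the ball of radius $r$ around its center. Subdivide these trees by Fact~\ref{fact:tree}, with weights $\mu$. The bound on $|C|$ follows from $\mu(C)\le PM$ and Lemma~\ref{lemma:weighted}(i).
\end{proof}

Let $N$ be the number of clusters, so that
\begin{equation}\label{eq:N}
NM\le(\D+1)W\;.
\end{equation}
To choose which edges between clusters to keep, we use a spectral sparsifier in the sense of~\cite{BSS}. We need it to be sparse locally and not just on average. The following lemma is proved in Section~\ref{sec:add}.

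\begin{lemma}\label{lemma:sparsify}
Let a loopless multigraph have edge weights $c_e>0$. There are a set $\F$ of its edges, weights $\tilde c_e>0$ on $\F$, and an orientation of $\F$ with all out-degrees at most $1000$, such that for every function $g$ on the vertices,
$$\frac12\sum_{e=uv}c_e(g(u)-g(v))^2\le\sum_{e=uv\in\F}\tilde c_e(g(u)-g(v))^2\le2\sum_{e=uv}c_e(g(u)-g(v))^2\;.$$
\end{lemma}

Give each edge $xy$ of $G[\supp f]$ the weight $f(x)f(y)$, contract the clusters, and delete loops. Let $\F$ and $\tilde c$ be obtained from this multigraph by Lemma~\ref{lemma:sparsify}. Taking $g$ to be the indicator of a single cluster $C$ shows that
\begin{equation}\label{eq:degree}
\sum_{e\in\F\text{ incident with }C}\tilde c_e\le2\mu(C)\le2PM\;.
\end{equation}
Choose a root $z_C$ in each cluster. For an edge $e\in\F$ directed from $C$ to $C'$, let $R_e$ be the path that goes from $z_C$ along $T_C$ to $e$, crosses $e$, and continues along $T_{C'}$ to $z_{C'}$. Its length is at most $8r+1$. The \emph{skeleton} is the union of the roots and the paths $R_e$.

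\subsection{The ballast}

A \emph{bag} is a set of between $M$ and $PM$ vertices that induces a connected graph. A \emph{linkage} for a family of disjoint bags consists of edge-disjoint paths of length at most $P^7$, one starting in each bag, which end in distinct clusters. Paths of length $0$ are allowed.

\begin{lemma}\label{lemma:ballast}
There is a family of at least $N/P^{10}$ disjoint bags that has a linkage, and whose union $B$ satisfies $|\partial B|\le|B|/(2P)$.
\end{lemma}

\begin{proof}
Take a largest family of disjoint bags, possibly empty, that has a linkage and satisfies the boundary condition. Suppose it has fewer than $N/P^{10}$ bags. Let $O$ be the union of the bags, the paths, and the clusters in which the paths end. Each bag, with its path and cluster, contributes at most $P^2M$ to $\mu(O)$. So $\mu(O)\le P^{-7}W$ by~(\ref{eq:N}). By~(\ref{eq:ims}) and Lemma~\ref{lemma:weighted}(ii), the function $f_1=f\one_{V\sm O}$ has
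$$Q(f_1)\le Q(f)+2\mu(O)\le3P^{-7}W\qquad\text{and}\qquad\|f_1\|^2\ge W/2\;.$$
By Fact~\ref{fact:cheeger}, the set $\supp f\sm O$ has a $P^{-3}$-closed subset. Let $Z$ be a smallest one, and let $X$ be a smallest $P^{-2}$-closed subset of $Z$.

By minimality $G[X]$ is connected, and $|X|\ge e^{K/2}\ge M$. Use Fact~\ref{fact:tree} to partition $X$ into bags. Greedily build a linkage inside $G[Z]$ for some of these bags, until no further path can be added. Let $X'$ be the union of the bags that receive no path.

Suppose first that $|X'|\le P^{-3}|X|$. Then
$$|\partial(X\sm X')|\le P^{-2}|X|+\D|X'|\le|X\sm X'|/(2P)\;.$$
Since $Z$ avoids $O$, the new bags, paths and clusters are disjoint from the old ones. We can therefore add the bags of $X\sm X'$ to our family, contradicting its maximality.

So $|X'|>P^{-3}|X|$, and we turn to ball growing~\cite{LR}. Delete from $G[Z]$ the edges of the new paths, of which there are at most $P^7|X|/M$. Let $Y_i$ be the set of vertices within distance $i$ of $X'$ in the remaining graph. No path can be added, so each vertex of $Y_{P^7}$ lies in a cluster in which one of the new paths ends.\footnote{We take $P$ to be an integer, as we may by increasing $C_0$ slightly.} Hence
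$$|Y_{P^7}|\le e^{5P^2}|X|\le e^{6P^2}|Y_0|\;.$$
It follows that $|Y_{i+1}|\le(1+P^{-4})|Y_i|$ for some $i<P^7$. The set $Y=Y_i$ satisfies
$$e(Y,Z\sm Y)\le\D P^{-4}|Y|+P^7|X|/M\le P^{-3}|Y|\;.$$
By Claim~\ref{claim:trim}, $Y$ is $3P^{-3}$-closed in $G$. Claim~\ref{claim:shrink} with $t=P^3$ now gives a $4P^{-3}$-closed subset of $Y$ with fewer than $2^{1-P^3}e^{5P^2}|X|<|X|$ vertices. This contradicts the choice of $X$.
\end{proof}

\subsection{Putting it all together}

Take the bags and the linkage from Lemma~\ref{lemma:ballast}. Extend each path of the linkage along the tree of its cluster to the root. Let $U$ consist of $B$, the vertices of the extended paths, and the vertices of the skeleton. There are at most $N$ bags and at most $1000N$ edges in $\F$, so
$$|U\sm B|\le P^{22}N\;,\qquad\text{while}\qquad|B|\ge MN/P^{10}=P^{24}N\;.$$
Hence $|\partial U|\le|B|/(2P)+\D|U\sm B|\le|U|/P$. To finish the proof of Lemma~\ref{lemma:core} we show that $H=G[U]$ is good.

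For $g:U\to\R$ define $\hat g:V\to\R$ by $\hat g(x)=g(z_C)$ for $x$ in the cluster $C$, and $\hat g=0$ outside $\supp f$. The next claim compares $H$ with the weighted graph.

\begin{claim}\label{claim:compare}
We have $|U|\le P^3W$, and every $g:U\to\R$ satisfies
\begin{align}
Q_f(\hat g)&\le P^{57}Q_H(g)\;,\label{eq:energy}\\
\|g\|^2&\le P^3\|f\hat g\|^2+P^{73}Q_H(g)\;.\label{eq:norm}
\end{align}
\end{claim}

\begin{proof}
By Lemma~\ref{lemma:sparsify} and Cauchy--Schwarz along each $R_e$,
$$Q_f(\hat g)\le2(8r+1)\sum_{e\in\F}\tilde c_e\,Q_{R_e}(g)\;.$$
An edge of $T_C$ lies on $R_e$ only if $e$ is incident with $C$, and an edge $e\in\F$ lies only on $R_e$. By~(\ref{eq:degree}), the right-hand side is therefore at most $4(8r+1)PM\cdot Q_H(g)$. This proves~(\ref{eq:energy}).

Next we cover $U$ by small connected graphs, one for each cluster. Order $\F$ arbitrarily. If $e\in\F$ enters $C'$, let $R'_e$ be $R_e$ stopped at its first vertex in $C'$ that lies on $R_{e'}$ for an earlier edge $e'$ entering $C'$. If there is no earlier such edge, let $R_e'=R_e$. Two paths toward the root of $T_{C'}$ coincide once they meet. So the paths $R'_e$ together still cover all vertices of the paths $R_e$, and those that enter $C'$ share no edge of $T_{C'}$.

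Let $H_C$ be the union of $z_C$, the paths $R'_e$ with $e$ leaving $C$, and, if a bag is linked to $C$, the graph induced by this bag together with its extended path. Each $H_C$ is a connected subgraph of $H$ with at most $PM+P^{22}\le P^{36}$ vertices, and these graphs cover $U$. With~(\ref{eq:N}) this gives $|U|\le P^{36}N\le P^3W$.

Every edge belongs to at most four of the graphs $H_C$. Indeed, it can appear once as an edge of a bag, once on a path of the linkage, once as an edge of $T_C$ in $H_C$, and once as an edge of $\F$ or of the part of some $R'_e$ in the cluster that $e$ enters. For a vertex $v$ of $H_C$ we have $g(v)^2\le2g(z_C)^2+2P^{36}Q_{H_C}(g)$. Summing,
$$\|g\|^2\le2P^{36}\sum_Cg(z_C)^2+8P^{72}Q_H(g)\;.$$
Finally, $\mu(C)\ge M$ and~(\ref{eq:mu}) give
$$M\sum_Cg(z_C)^2\le2Q_f(\hat g)+(3\D+1)\|f\hat g\|^2\;.$$
Together with~(\ref{eq:energy}), these two inequalities yield~(\ref{eq:norm}).
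\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:core}]
Let $m=|U|$, and let $g:U\to\R$ have support of size $1\le s\le e^{-\nu}m$. Put $\ell=\ln(m/s)$. Then $\nu\le\ell\le K$, and in particular $\alpha\ell\le1$.

Suppose first that $\ell\ge12P^2$. The support of $\hat g$ meets at most $s$ clusters, so its size is at most
$$se^{5P^2}\le P^3We^{5P^2-\ell}\le e^{-\ell/2}W\;.$$
Since $\ell/2\ge\nu/2\ge d$, Lemma~\ref{lemma:weighted}(iii) gives $\|f\hat g\|^2\le4Q_f(\hat g)/(\alpha\ell)$. By Claim~\ref{claim:compare},
$$\|g\|^2\le\frac{2P^{73}}{\alpha\ell}\,Q_H(g)\;.$$

Suppose now that $\ell<12P^2$. Then $\nu<12P^2$, so $d\le1/2$. By Lemma~\ref{lemma:weighted}(iv) there is $b$ with $\|f(\hat g-b)\|^2\le4Q_f(\hat g)/\alpha$. Applying Claim~\ref{claim:compare} to $g-b$ gives $\|g-b\|^2\le2P^{73}Q_H(g)/\alpha$. Since $s\le m/2$, we have $\|g-b\|^2\ge\|g\|^2-(\sum_xg(x))^2/m\ge\|g\|^2/2$. Therefore
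$$\|g\|^2\le\frac{4P^{73}}{\alpha}\,Q_H(g)\le\frac{48P^{75}}{\alpha\ell}\,Q_H(g)\;.$$

In both cases $Q_H(g)\ge P^{-76}\alpha\ell\|g\|^2\ge\gamma\,(\ell/\ln n)\|g\|^2$, because $K\le\ln n$. So the $P^{-1}$-closed set $U$ induces a good graph, contrary to our assumption. This proves Lemma~\ref{lemma:core}, and with it Theorems~\ref{theo:main} and~\ref{theo:gap}.
\end{proof}

\section{Proof of Theorem \ref{theo:general}}\label{sec:general}

We prove Theorem~\ref{theo:general} and Corollary~\ref{coro:general} together, by the standard reduction to bounded degree. There is an absolute constant $\D_0$ such that for every $j\ge1$ some $j$-vertex graph has maximum degree less than $\D_0$ and edge expansion at least $1$. Replace each vertex $v$ of $G$ by such a graph on $\deg(v)$ vertices, called the \emph{ports} of $v$, and let each edge of $G$ join two ports, using every port once. The resulting graph $G^\circ$ has maximum degree at most $\D_0$, at most $n^2$ vertices, and at most $\D_0|E(G)|$ edges.

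Apply Theorem~\ref{theo:main} to $G^\circ$ with $n^2$ in place of $n$, with $\e/(2\D_0)$ in place of $\e$, and with a value of $k$ to be chosen below. At most $\e|E(G)|/2$ edges are deleted. Let $A_1,A_2,\ldots$ be the components that contain an edge of $G$. Let $H_i\sub G$ be formed by the edges of $G$ in $A_i$, and let $U_i$ be the set of vertices of $H_i$ having more than half of their ports in $A_i$. The graphs $H_i$ are edge-disjoint and the sets $U_i$ are disjoint.

Call a port of $v$ \emph{stray} if its component contains at most half of the ports of $v$. By expansion, the number of stray ports is at most twice the number of deleted edges that join two ports of the same vertex. An edge of $G$ that is not deleted and has no stray port lies in some $H_i[U_i]$. So at most $\e|E(G)|$ edges lie outside these graphs, and we have an $\e$-near-decomposition.

Since $A_i$ is connected, each of its ports belongs to a vertex of $H_i$. For $g:V(H_i)\to\R$, let $g^\circ:V(A_i)\to\R$ take the value $g(v)$ on the ports of $v$. There are at least $\deg_{H_i}(v)$ such ports in $A_i$. Hence
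$$Q_{A_i}(g^\circ)=Q_{H_i}(g)\;,\qquad\|g^\circ\|^2\ge\sum_v\deg_{H_i}(v)g(v)^2\;,\qquad\Ent_\one(g^\circ)\ge\Ent_{\deg_{H_i}}(g)\;.$$
By the first two relations and the min-max principle, $\tilde\lambda_j(H_i)\ge\lambda_j(A_i)$ for all $j\le|V(H_i)|$.

With $k=\log(n^2)$, this gives Theorem~\ref{theo:general}. For the same $k$, the third relation transfers the inequality~(\ref{eq:lsi}) from $A_i$ to the simple random walk on $H_i$. The first part of Corollary~\ref{coro:general} then follows as in the proof of Corollary~\ref{coro:mix}. For the second part, take $k=1/\eta$ and apply Lemma~\ref{lemma:heat} to $A_i$ with $x=\eta$. \qed

\section{Missing Proofs}\label{sec:add}

\subsection{Proof of Lemma~\ref{lemma:sparsify}}

We use the following strengthening, due to Kyng, Luh and Song, of the theorem of Marcus, Spielman and Srivastava~\cite{MSS}.

\begin{theo}[\cite{KLS}, Theorem~1.4]\label{theo:KLS}
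Let $\xi_e$ be finitely many independent real random variables of finite support, let $u_e$ be real vectors, and let $\sigma^2=\|\sum_e\Var(\xi_e)(u_eu_e^T)^2\|$. Then some outcome satisfies $\|\sum_e(\xi_e-\E\xi_e)u_eu_e^T\|\le4\sigma$.
\end{theo}

\begin{proof}[Proof of Lemma~\ref{lemma:sparsify}]
Write the Laplacian as $L=\sum_ec_eb_eb_e^T$, where $b_e$ is the signed incidence vector of $e$. Let $L^+$ be its pseudoinverse and put $\ell_e=c_eb_e^TL^+b_e$. In each component choose a random spanning tree, with probability proportional to the product of its edge weights. By Kirchhoff's formula, $\ell_e$ is the probability that $e$ is chosen.

Fix a root in each component and direct the trees toward the roots. Orient each edge $e$ of the multigraph in the direction in which it is more likely to be used, and let $t(e)$ be its tail. Then $e$ is used in this direction with probability at least $\ell_e/2$. Since at most one tree edge leaves any vertex,
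$$\sum_{e:\,t(e)=v}\ell_e\le2\qquad\text{for every vertex }v\;.$$

Let $u_e$ be the concatenation of the vectors $\sqrt{c_e}\,(L^+)^{1/2}b_e$ and $\sqrt{\ell_e}\,\one_{t(e)}$, so that $\|u_e\|^2=2\ell_e$. The matrix $\sum_eu_eu_e^T$ is positive semidefinite and its two diagonal blocks have norms at most $1$ and $2$. So its norm is at most $3$. Put $p_e=\min\{1,400\ell_e\}$, and let $\xi_e$ equal $1/p_e$ with probability $p_e$ and $0$ otherwise. Then $\E\xi_e=1$ and $\Var(\xi_e)\le1/(400\ell_e)$. Hence $\sigma^2\le6/400$ and $4\sigma\le1/2$.

Take the outcome given by Theorem~\ref{theo:KLS}, and let $\F=\{e:\xi_e\ne0\}$ and $\tilde c_e=\xi_ec_e$. The first diagonal block shows that the new Laplacian lies between $\frac12L$ and $\frac32L$. The second shows that $\sum_{t(e)=v}\xi_e\ell_e\le5/2$ for every $v$. Each non-zero term of this sum is at least $1/400$, so at most $1000$ edges of $\F$ leave $v$.
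\end{proof}

\subsection{Proof of Lemma~\ref{lemma:heat}}

\begin{proof}[Proof of Lemma~\ref{lemma:heat}]
Fix a vertex $v$ of $H$. For $\theta\ge0$ let $p_\theta=e^{-\theta L}\one_v$, which is a probability vector, and put $w=\|p_\theta\|^2$ and $y=\ln(mw/4)$. Then $w'=-2Q_H(p_\theta)$, so $y$ is non-increasing in $\theta$, and initially $y\le\ln n$.

The function $g=\max\{p_\theta-w/4,\,0\}$ has support of size at most $4/w=me^{-y}$. It satisfies $Q_H(g)\le Q_H(p_\theta)$, and $\|g\|^2\ge w/2$ because $g^2\ge p_\theta^2-wp_\theta/2$. As long as $y\ge(\ln n)/k$, inequality~(\ref{eq:good}) applies to $g$ and gives $y'\le-\gamma y/\ln n$. Hence $y\le(\ln n)/k$ at time $t=\gamma^{-1}\ln k\ln n$, that is, $\|e^{-tL}\one_v\|^2\le4n^{1/k}/m$. Summing over $v$ bounds the trace. Each eigenvalue that is at most $x$ contributes at least $e^{-2tx}$ to the trace, which gives the second assertion.
\end{proof}

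\section{Concluding Remarks and Open Problems}\label{sec:conc}

\begin{itemize}

\item We do not know whether Theorem~\ref{theo:gap} holds for the normalized gap with no dependence on $\D$, that is, whether the pieces in Theorem~\ref{theo:general} can be made vertex-disjoint. The obstacle in our proof is the skeleton. A vertex on one of its paths may contribute just two useful edges, while all its other edges join the boundary. For large degrees one seems to need a skeleton that is itself dense.

\item Can the powers of $\log\log n$ be removed, so that every bounded-degree graph is close to a disjoint union of graphs with gap $\Omega(1/\log n)$? In our argument a loss arises, among other places, from the diameter of the clusters, which grows with the logarithm of the range of the weights.

\item Our results are existential. The proof uses smallest closed sets, optimal splittings and Theorem~\ref{theo:KLS}, and we have not given efficient versions of these steps. It would be interesting to find decompositions with gap $1/\log^{1+o(1)}n$ in polynomial time, as was recently done for edge expansion and flow expansion in~\cite{BJS}.

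\end{itemize}

\end{document}
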